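\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linesnumbered,algoruled,vlined]{algorithm2e}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Av}{\overline{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{Submodular Maximization over Matchings and Two Matroids:\\ Beyond $1/e$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a $(0.41-\eps)$-approximation for maximizing a non-negative, non-monotone submodular function over the intersection of two matroids, or over the $b$-matchings of a graph. The best previous guarantee was $1/4-\eps$, which goes back to the local search of Lee, Sviridenko and Vondr\'ak [APPROX 2009], and no algorithm making polynomially many queries reaches $0.471$. Our guarantee is unchanged if a constant number of knapsack constraints is imposed as well. The algorithm is a random walk on integral solutions, steered by a fractional point that is never rounded.
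\end{abstract}

\section{Introduction}

Let $V$ be a finite set. We call $f:2^V\to\R_+$ \emph{submodular} if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B\subseteq V$. We consider the problem of maximizing such a function over a down-closed family $\I\subseteq 2^V$, given a value oracle for $f$ and a membership oracle for $\I$. The function need not be monotone, so cut functions of graphs and digraphs are included.

The standard method first optimizes the multilinear extension $F$ of $f$ over a polytope and then rounds. For the first step, Feldman, Naor and Schwartz~\cite{FNS11} obtained the ratio $1/e$, and Ene and Nguyen~\cite{EN16} showed that it can be exceeded, reaching $0.372$. The ratio has since risen to $0.385$~\cite{BF19}, $0.401$~\cite{BF24}, $4/9$~\cite{AL26} and $2\sqrt3-3>0.464$~\cite{AD26}. A ratio of $0.471$ requires exponentially many queries, even for one matroid or a cardinality constraint~\cite{FK26,AL26}. The problem is therefore close to settled when rounding is lossless, as it is for a single matroid.

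This progress has not reached the other two classical packing constraints, matchings and matroid intersection. Their polytopes are integral and we can optimize linear functions over them, but rounding loses value. For example, on a $4$-cycle let $f(S)$ count how many of the two perfect matchings meet the edge set $S$. Every matching has value at most $1$, while $F(\frac12\one)=3/2$. Multiplying the worst-case factors of the two steps can thus never give more than $\frac23\cdot0.471<0.32$. To our knowledge, the best ratio is still $1/4-\eps$, obtained by local search: see Lee, Sviridenko and Vondr\'ak~\cite{LSV10} for two matroids, and Feldman, Naor, Schwartz and Ward~\cite{FNSW11} for $b$-matchings and other $2$-exchange systems.\footnote{A down-closed family $\I$ is a \emph{$2$-exchange system} if for all $S,O\in\I$ there are sets $D(o)\subseteq S\setminus O$, for $o\in O\setminus S$, with the following properties: $|D(o)|\le2$; each element lies in at most two of the sets; and $(S\setminus\bigcup_{o\in A}D(o))\cup A\in\I$ for every $A\subseteq O\setminus S$.} We close more than two thirds of the gap between this ratio and the hardness bound.

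\begin{theorem}\label{thm:main}
Fix $\eps>0$ and an integer $d\ge0$. Let $f$ be a non-negative submodular function. Let $\I$ be the intersection of two matroids or a $2$-exchange system, such as the $b$-matchings of a graph. There is a randomized polynomial-time algorithm for maximizing $f$ subject to $\I$ and $d$ knapsack constraints whose solution has expected value at least $(0.41-\eps)\OPT$. If $f$ is monotone, the expected value is at least $(1/2-\eps)\OPT$.
\end{theorem}

The main case is $d=0$. For $d\ge1$ the monotone guarantee also improves on earlier work: with two matroids and one knapsack, the best ratio we know of is $(1-e^{-3})/3<0.317$~\cite{SSS19}. The theorem does not improve the ratio for a single matroid, and the optimal ratio for two matroids remains open.

\subsection{Our techniques}

Let $O$ be an optimal solution. A set $S$ that cannot be improved along a short alternating path satisfies, up to a small error,
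\[ 2f(S)\ge f(S\cup O)+f(S\cap O). \]
The same inequality holds on average along a random walk whose expected gain is always at least that of a random exchange with $O$, because the average gain of a long walk is close to zero. To lower bound the right-hand side we count weights. If a non-negative combination of sets puts weight at least $a$ on each element of $O$ and at most $b$ on each other element, then its value is at least $(a-b)f(O)$. Let $x_i$ be the fraction of time that element $i$ spends in $S$. Its weight above is $1+x_i$ if $i\in O$, and $x_i$ otherwise. A frequent element is thus harmful if it is outside $O$, and it has weight to spare if it is inside $O$. We exploit this in three steps.

First, we fix the frequencies in advance. Each step of the walk solves a linear program that penalizes deviations from a target vector $\bx$. The dual solutions are used to update $\bx$ by online gradient ascent. On average, each element then enters $S$ at rate $\bx_i$ and leaves at rate $1-\bx_i$. We have no control over the correlations between elements, and the weight count needs none.

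Second, we let elements fade. An element enters $S$ at a \emph{level} $c\in[0,1]$ that depends on $\bx_i$, and its level then decreases with time. The walk is guided by the Lov\'asz extension of $f$ at the vector of levels. An element of $O\setminus S$ is credited with the level $c$ at which it could enter. An element outside $O$ is charged only its average level, which is of order $c^2$.

Third, we recover the elements of $O$ that have faded but are still in $S$, by running Double Greedy between each level set and $S$. The guarantee of Double Greedy includes the values at the two ends of the box, and these terms pay for the fading. In the end, $5/2$ times the value of our solution dominates a combination with $a=5/4$ and $b=9/40$. This gives the ratio $\frac25(\frac54-\frac9{40})=0.41$.

\smallskip\noindent
{\bf Comparison with the work of \cite{EN16} and \cite{AL26,AD26}.}
Ene and Nguyen combine a dampened process with Double Greedy on a box, building on~\cite{BFNS14}, and we use the same two ingredients. Fading is also related to the idea of Buchbinder and Feldman~\cite{BF19} of admitting harmful elements only late. The idea of learning a fractional point by online linear optimization, and treating each element according to its coordinate, comes from the upper-linearization method~\cite{PA24,AL26,AD26}. Those analyses evaluate $f$ under product distributions, which need not be realizable by matchings. Ours uses only the statistics of single elements along a walk on feasible sets.

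\subsection{Related work}

Local search for non-monotone functions under several matroids was introduced in~\cite{LMNS09}. The short exchanges that we use are those of~\cite{LSV10,FNSW11}. They also appear in rounding schemes for budgeted matchings~\cite{CVZ11} and in monotone maximization over nearly perfect matchings~\cite{CRSVZ26}. For a large number of matroids, better ratios were recently obtained in~\cite{FW26,ST26}. Search guided by an auxiliary potential was used for a single matroid in~\cite{FW14}, and random swap processes for a single matroid appear in~\cite{BFNS14,GKSS26,KOSS26}. Contention resolution~\cite{CVZ14} rounds a fractional bipartite matching with a factor of about $0.476$~\cite{BZ22}; together with~\cite{AD26} this gives about $0.221$.

\section{Preliminaries}

Let $n=|V|\ge2$. We assume that every singleton is feasible. Let $M=\max_{|S|\le1}f(S)$, so that $M\le\OPT$ and $f(S)\le nM$ for all $S$. The case $M=0$ is trivial, and in Sections~\ref{sec:algorithm} and~\ref{sec:analysis} we scale $f$ so that $M=1$. We write $\one_S$ for the indicator vector of $S$, and $\bw(S)=\langle\bw,\one_S\rangle$. Constants hidden by $O(\cdot)$ are absolute.

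The \emph{level sets} of $\bz\in[0,1]^V$ are the sets $\{\bz>\theta\}=\{i:\bz_i>\theta\}$ for $\theta\in[0,1)$. There are at most $n+1$ of them. The \emph{Lov\'asz extension} of $f$ is
\[ \hat f(\bz)=\int_0^1 f(\{\bz>\theta\})\,d\theta. \]
It is convex when $f$ is submodular~\cite{Lov83}, so Jensen's inequality gives the following.

\begin{claim}\label{cl:lovasz}
If $R$ is a random set and $\br_i=\Pr[i\in R]$, then $\Ex f(R)\ge\hat f(\br)$.
\end{claim}

\begin{claim}\label{cl:count}
Let $a\le1$ and $b\ge0$. Suppose that $\Pr[i\in R]\ge a$ for all $i\in O$ and $\Pr[i\in R]\le b$ for all $i\notin O$. Then $\Ex f(R)\ge(a-b)f(O)$. If $f$ is monotone, then $\Ex f(R)\ge af(O)$.
\end{claim}
\begin{proof}
The set $\{\br>\theta\}$ contains $O$ for $\theta<a$ and equals $O$ for $b\le\theta<a$. Apply Claim~\ref{cl:lovasz} and $f\ge0$.
\end{proof}

We use the randomized Double Greedy algorithm of~\cite{BFNS15}, with the form of its guarantee that keeps the two endpoints (see~\cite[Section~3]{EN16}).

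\begin{claim}\label{cl:dg}
Given a submodular function $g$ and sets $X\subseteq S$, Double Greedy finds in polynomial time a random set $U$ with $X\subseteq U\subseteq S$ such that, for every $Y$ with $X\subseteq Y\subseteq S$,
\[ \Ex g(U)\ge\tfrac12g(Y)+\tfrac14g(X)+\tfrac14g(S). \]
\end{claim}

\section{Short exchanges}\label{sec:exchange}

Fix an integer $p\ge1$, and let $\delta=1/(p+1)$ and $L=3p$. A \emph{move} at $S\in\I$ is a pair $(A,B)$ with $A\subseteq V\setminus S$, $B\subseteq S$, $1\le|A\cup B|\le L$ and $(S\setminus B)\cup A\in\I$. A \emph{plan} $\lambda$ at $S$ assigns non-negative weights to the moves so that
\[ \lambda(i):=\sum_{(A,B):\,i\in A\cup B}\lambda_{A,B}\le1\qquad\text{for all }i\in V. \]
The total weight of a plan is at most $n$. Its \emph{destination} is the vector $\bu(\lambda)\in[0,1]^V$ whose $i$-th coordinate is $\lambda(i)$ for $i\notin S$ and $1-\lambda(i)$ for $i\in S$.

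Apart from down-closedness, the following is the only property of $\I$ used in Sections~\ref{sec:algorithm} and~\ref{sec:analysis}. It restates the exchange arguments of~\cite{LSV10,FNSW11}, and we prove it in Appendix~\ref{app:exchange}.

\begin{lemma}\label{lem:exchange}
Let $\I$ be the intersection of two matroids or a $2$-exchange system. For all $S,O\in\I$ there is a plan at $S$ with destination $(1-\delta)\one_O$.
\end{lemma}

\section{The algorithm}\label{sec:algorithm}

The algorithm keeps a target $\bx$ in the polytope $C=\{\bx\in[0,1]^V:\langle\bw^j,\bx\rangle\le1,\ j=1,\dots,d\}$, where $\bw^j\ge\zero$. Without knapsack constraints, $C$ is the cube. We set
\[ \eta=\delta^2/n,\qquad T=1/\eta^2,\qquad \Lambda=3n^2/\eta,\qquad N=(2n\Lambda/\eta)^2. \]
There are $N$ rounds. Each is a walk of $T$ steps, during which $\bx$ is fixed.

\paragraph{Levels.}
In each step, every level $z$ is replaced by
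\[ \phi(z)=\max\Big\{0,\ \frac{z-\eta/2}{1-\eta/2}\Big\}. \]
Note that $\phi(1)=1$ and $\phi(z)\le z$. If $z'=\phi(z)>0$, then
\begin{equation}\label{eq:fade}
z-z'=\tfrac\eta2(1-z').
\end{equation}
Write $\phi^k$ for the $k$-th iterate. For $x\in[0,0.9]$ define
\begin{align*}
c(x)&=\max\Big\{0,\ 1-\frac{0.225}{1-x}\Big\}, &
h_x(z)&=\eta\sum_{k\ge0}\big(1-\eta(1-x)\big)^k\phi^{k+1}(z),\\
b(x)&=x(1-x)\,h_x(c(x))+\frac x4, &
m(x)&=(1-x)(1-c(x)).
\end{align*}
We use $h_x$ only for $z\le c(x)\le0.775$. There the sum has $O(1/\eta)$ non-zero terms, by~\eqref{eq:fade}. Let
\[ \pi(x)=\frac{m(x)-b(x)}{m(x)-b(x)+5x/4}\ \text{ if } m(x)>b(x),\qquad \pi(x)=0\ \text{ otherwise.} \]
At the start of a round we draw an \emph{entry level} $c_i$ for each element and a set $Z$ of \emph{ignored} elements, as follows.
\begin{itemize}
\item If $\bx_i\le0.9$, then $i\notin Z$. We set $c_i=1$ with probability $\pi(\bx_i)$, and $c_i=c(\bx_i)$ otherwise.
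\item If $\bx_i>0.9$, then $c_i=0$. We put $i$ in $Z$ with probability $1-0.9/\bx_i$.
\end{itemize}
The round works with the non-negative submodular function $g(S)=f(S\setminus Z)$.

\paragraph{The walk.}
A \emph{state} is a pair $(S,\bz)$, where $S\in\I$ and $\bz\in[0,1]^V$ vanishes outside $S$. Its potential is
\[ \Phi(S,\bz)=\hat g(\bz)+\tfrac14g(S)\in[0,5n/4]. \]
Applying a move $(A,B)$ replaces $S$ by $(S\setminus B)\cup A$, sets $\bz_i=0$ for $i\in B$, and sets $\bz_i=c_i$ for $i\in A$. Let $\Delta_{A,B}$ be the resulting change in $\Phi$. The \emph{gain} of a plan is $G(\lambda)=\sum\lambda_{A,B}\Delta_{A,B}$. To \emph{execute} a plan, we apply at most one move, choosing $(A,B)$ with probability $\eta\lambda_{A,B}$. This is possible because $\eta n\le1$.

The walk chooses its plan by solving
\begin{equation}\label{eq:lp}
\max_\lambda\big[G(\lambda)-\Lambda\|\bu(\lambda)-\bx\|_1\big]
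=\min_{\|\by\|_\infty\le\Lambda}\ \max_\lambda\big[G(\lambda)-\langle\by,\bu(\lambda)-\bx\rangle\big].
\end{equation}
The equality is the minimax theorem. The two sides are dual linear programs of size $n^{O(p)}$.

\begin{algorithm}[t]
\caption{Random walk with fading levels}\label{alg:main}
$\bx\gets\zero$\;
\For{$N$ rounds}{
 Draw the entry levels and $Z$ from $\bx$, and let $g(\cdot)=f(\cdot\setminus Z)$\;
 $S_0\gets\emptyset$, $\bz^{(0)}\gets\zero$\;
 \For{$t=0,\dots,T-1$}{
  \tcp{Double Greedy stage}
  For each level set $X$ of $\bz^{(t)}$, run Double Greedy for $g$ between $X$ and $S_t$\;
  Let $U_t$ be the best set under $g$ among these outputs, the level sets, and $S_t$\;
  Record $U_t\setminus Z$\;
  \tcp{Exchange stage}
  $\tilde\bz^{(t)}\gets\phi(\bz^{(t)})$, coordinate by coordinate\;
  Find optimal solutions $\lambda^{(t)}$ and $\by^{(t)}$ of~\eqref{eq:lp} at the state $(S_t,\tilde\bz^{(t)})$\;
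  Execute $\lambda^{(t)}$ at this state to obtain $(S_{t+1},\bz^{(t+1)})$\;
 }
 \tcp{Update the target}
 $\bar\by\gets\frac1T\sum_t\by^{(t)}$\;
 $\bx\gets$ the Euclidean projection of $\bx+\bar\by/(\Lambda\sqrt N)$ onto $C$\;
 Round each coordinate of $\bx$ down to a multiple of $1/N$\;
}
Return the best recorded set\;
\end{algorithm}

The full procedure is Algorithm~\ref{alg:main}. Every recorded set is contained in some $S_t$ and hence belongs to $\I$. Rounding $\bx$ down keeps it in $C$ and keeps the bit length of all numbers polynomial. The running time is therefore polynomial for fixed $p$.

\section{The analysis}\label{sec:analysis}

Let $\Av$ denote the expectation over the algorithm's random choices, a uniformly random round, and a uniformly random step $t\in\{0,\dots,T-1\}$. This section proves the following.

\begin{theorem}\label{thm:walk}
For every $O\in\I$ with $\one_O\in C$,
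\[ \Av f(U_t\setminus Z)\ge(0.41-O(\delta))f(O)-\delta M. \]
If $f$ is monotone, $0.41$ can be replaced by $1/2$.
\end{theorem}

For $d=0$ this gives Theorem~\ref{thm:main}, with $p=O(1/\eps)$.

Fix $O$ and let $\bx^*=(1-\delta)\one_O\in C$. Let $G_t$ and $\bu^{(t)}$ be the gain and the destination of $\lambda^{(t)}$. Let $G_t^*$ be the gain, at the same state, of a plan with destination $\bx^*$; such a plan exists by Lemma~\ref{lem:exchange}. Let $v_t$ be the expectation of $g(U_t)$ over the coins of Double Greedy. These coins do not affect the walk, and $\Av v_t=\Av f(U_t\setminus Z)$.

\subsection{Analysis of the target $\bx$}

We first show that the walk gains as much as it would by moving toward $O$, and that it follows its target.

\begin{lemma}\label{lem:target}
We have $\Av G_t^*\le\Av G_t+\eta$ and $\Av\|\bu^{(t)}-\bx\|_1\le\eta$.
\end{lemma}
\begin{proof}
Substituting the plan with destination $\bx^*$ into the right-hand side of~\eqref{eq:lp} gives
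\begin{equation}\label{eq:dual}
G_t^*+\Lambda\|\bu^{(t)}-\bx\|_1\le G_t+\langle\by^{(t)},\bx^*-\bx\rangle.
\end{equation}
We bound the last term by the usual argument for online gradient ascent~\cite{Zin03}. Let $\gamma=1/(\Lambda\sqrt N)$, and let $\bx'$ be the target that follows $\bx$. Projection does not increase the distance to $\bx^*$, and rounding increases the squared distance by at most $2n/N$. Since $\gamma^2\|\bar\by\|_2^2\le n/N$,
\[ \|\bx'-\bx^*\|_2^2\le\|\bx-\bx^*\|_2^2-2\gamma\langle\bar\by,\bx^*-\bx\rangle+3n/N. \]
The initial squared distance is at most $n$. Summing over the rounds gives
\[ \Av\langle\by^{(t)},\bx^*-\bx\rangle\le\frac{4n}{2\gamma N}=\eta. \]
With~\eqref{eq:dual}, this proves the first claim. Every gain has absolute value at most $5n^2/4$, so~\eqref{eq:dual} also gives $\Lambda\,\Av\|\bu^{(t)}-\bx\|_1\le5n^2/2+\eta\le3n^2$.
\end{proof}

\subsection{Analysis of the potential $\Phi$}

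Over a long walk, the gain can only make up for what is lost by fading.

\begin{lemma}\label{lem:upper}
$\Av G_t\le\frac12\Av v_t-\frac12\Av\hat g(\tilde\bz^{(t)})+\frac54n\eta$.
\end{lemma}
\begin{proof}
For $\theta\in[0,1)$ we have $\{\tilde\bz^{(t)}>\theta\}=\{\bz^{(t)}>\frac\eta2+(1-\frac\eta2)\theta\}$. Every level set of $\bz^{(t)}$ has value at most $v_t$. Hence
\[ \hat g(\bz^{(t)})=\int_0^{\eta/2}g(\{\bz^{(t)}>\theta\})\,d\theta+\Big(1-\frac\eta2\Big)\hat g(\tilde\bz^{(t)})
\le\hat g(\tilde\bz^{(t)})+\frac\eta2\big(v_t-\hat g(\tilde\bz^{(t)})\big). \]
Executing the plan changes $\Phi$ by $\eta G_t$ in expectation. So the expected change of $\Phi$ in step $t$ is at least $\eta\big(G_t-\frac12v_t+\frac12\hat g(\tilde\bz^{(t)})\big)$. The total change in a round is at most $5n/4$. Divide by $\eta T=1/\eta$.
\end{proof}

Next we lower bound $G_t^*$. Fix a step, write $S=S_t$, and for $\theta\in[0,1)$ let
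\[ X_\theta=\{\tilde\bz^{(t)}>\theta\},\qquad O_\theta=\{i\in O\setminus S:c_i>\theta\},\qquad H_\theta=X_\theta\cup(O\cap S)\cup O_\theta. \]
The combination of sets whose weights we will count is
\begin{equation}\label{eq:gamma}
\Gamma_t=\int_0^1\big[g(H_\theta)+g(X_\theta\cap O)\big]\,d\theta+\tfrac14\big[g(S\cup O)+g(S\cap O)\big].
\end{equation}

\begin{lemma}\label{lem:lower}
$G_t^*\ge(1-\delta)\Gamma_t-2v_t-\frac12\hat g(\tilde\bz^{(t)})$.
\end{lemma}
\begin{proof}
Execute the plan with destination $\bx^*$, and let $R$ be the new level set at height $\theta$. An element belongs to $R$ with probability
\[ 1-\eta\delta\ \text{ on }X_\theta\cap O,\qquad 1-\eta\ \text{ on }X_\theta\setminus O,\qquad \eta(1-\delta)\ \text{ on }O_\theta, \]
and with probability $0$ elsewhere. These numbers are in decreasing order, so Claim~\ref{cl:lovasz} gives
\[ \Ex g(R)\ge\eta(1-\delta)\big[g(X_\theta\cup O_\theta)+g(X_\theta\cap O)\big]+\big(1-\eta(2-\delta)\big)g(X_\theta)+\eta\delta\,g(\emptyset). \]
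The same computation applies to the new solution, with $S$ and $O\setminus S$ in place of $X_\theta$ and $O_\theta$. Write $\hat g=\hat g(\tilde\bz^{(t)})$. The expected change of $\Phi$ is $\eta G_t^*$ and $g\ge0$, so
\begin{equation}\label{eq:local}
G_t^*\ge(1-\delta)Q-2\hat g-\tfrac12g(S),
\end{equation}
where $Q$ is the expression~\eqref{eq:gamma} with $X_\theta\cup O_\theta$ in place of $H_\theta$.

The sets $X_\theta\cup O_\theta$ and $X_\theta\cup(O\cap S)$ have union $H_\theta$ and intersection $X_\theta$. The second of them lies between $X_\theta$ and $S$, and $X_\theta$ is a level set of $\bz^{(t)}$. Submodularity and Claim~\ref{cl:dg} therefore give
\begin{align*}
g(X_\theta\cup O_\theta)&\ge g(H_\theta)+g(X_\theta)-g(X_\theta\cup(O\cap S))\\
&\ge g(H_\theta)+\tfrac32g(X_\theta)+\tfrac12g(S)-2v_t.
\end{align*}
Thus $Q\ge\Gamma_t-J$, where $J=2v_t-\frac32\hat g-\frac12g(S)$. We have $J\ge0$, because $\hat g\le v_t$ and $g(S)\le v_t$. Hence $(1-\delta)Q\ge(1-\delta)\Gamma_t-J$. Substituting this into~\eqref{eq:local} proves the lemma.
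\end{proof}

\subsection{Analysis of the levels}

It remains to lower bound $\Av\Gamma_t$. We will see that an element with entry level $c(x)$ has weight about $b(x)$ if it is outside $O$, and about $\frac54+b(x)-m(x)$ if it is in $O$. By definition, $m(x)\le0.225$. The next lemma gives the same bound for $b(x)$.

\begin{lemma}\label{lem:scalar}
For $x\in[0,0.9]$ we have $b(x)\le0.225$, and $0\le h_x\le1$ on $[0,c(x)]$.
\end{lemma}
\begin{proof}
If $x\ge0.775$, then $c(x)=0$, $h_x(0)=0$ and $b(x)=x/4\le0.225$. So assume $x<0.775$. Write $w=1-x$ and $c=c(x)=1-0.225/w$. By the AM--GM inequality,
\begin{align*}
(1+2x)c&=3.45-2w-0.675/w\le3.45-2\sqrt{1.35}<1.13,\\
xc&=1.225-w-0.225/w\le1.225-2\sqrt{0.225}<0.28.
\end{align*}
Let $\beta=1.07x$ and $\psi(z)=z^2+\beta z^3$. Since $1.07\cdot1.87>2$, for $z\in[0,c]$ we have
\begin{equation}\label{eq:super}
\tfrac12(1-z)\psi'(z)+(1-x)\psi(z)=z+\tfrac12z^2\big[\beta\big(3-(1+2x)z\big)-2x\big]\ge z.
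\end{equation}
The definition of $h_x$ gives
\begin{equation}\label{eq:rec}
h_x(z)=\eta\phi(z)+\big(1-\eta(1-x)\big)h_x(\phi(z)).
\end{equation}
We show that $h_x\le\psi$ on $[0,c]$, by induction on the number of applications of $\phi$ needed to reach $0$. Let $z'=\phi(z)$. If $z'=0$, then $h_x(z)=0$. Otherwise, we use the convexity of $\psi$ with~\eqref{eq:fade}, then~\eqref{eq:super}, and then the induction hypothesis with~\eqref{eq:rec}:
\[ \psi(z)\ge\psi(z')+\tfrac\eta2(1-z')\psi'(z')\ge\eta z'+\big(1-\eta(1-x)\big)\psi(z')\ge h_x(z). \]
As $\beta c<0.3$, it follows that $h_x\le1.3c^2\le1$ on $[0,c]$. Using $c=(0.775-x)/(1-x)$, we obtain
\begin{align*}
4(1-x)\big(0.225-b(x)\big)&\ge(1-x)(0.9-x)-5.2\,x(0.775-x)^2\\
&=0.9-5.02325x+9.06x^2-5.2x^3\\
&=(x-0.457)^2(4.3072-5.2x)+10^{-4}(4.455872-4.544x).
\end{align*}
The decimals are exact, and both terms on the last line are non-negative for $x\le0.775$.
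\end{proof}

\begin{lemma}\label{lem:averages}
Condition on the target, the entry levels and the set $Z$ of a round. Fix an element $i$ and write $x=\bx_i$. Let $\bar s$, $\bar z$ and $\rho$ be the expected averages over the round of $\one[i\in S_t]$, $\tilde\bz_i^{(t)}$ and $\|\bu^{(t)}-\bx\|_1$. Up to additive errors $O(\eta+\rho)$,
\[ \bar s=x,\qquad
\bar z=\begin{cases}x&\text{if }c_i=1,\\ x(1-x)h_x(c_i)&\text{if }0<c_i<1,\\ 0&\text{if }c_i=0.\end{cases} \]
\end{lemma}
\begin{proof}
Write $s_t=\one[i\in S_t]$, and let $u_t,z_t,\tilde z_t$ be the $i$-th coordinates of $\bu^{(t)},\bz^{(t)},\tilde\bz^{(t)}$. An absent element enters with probability $\eta u_t$, and a present one leaves with probability $\eta(1-u_t)$. So, given the past, $s_{t+1}-s_t$ has mean $\eta(u_t-s_t)$. Summing over $t$ and dividing by $\eta T$ gives $|\bar s-x|\le\eta+\rho$.

If $c_i=1$ then $\tilde z_t=s_t$, and if $c_i=0$ then $\tilde z_t=0$. Otherwise $c_i=c(x)$ and the level stays in $[0,c(x)]$. Given the past, $h_x(z_{t+1})$ has mean
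\[ \eta u_t(1-s_t)h_x(c_i)+\big(1-\eta(1-u_t)\big)h_x(\tilde z_t), \]
where we used that $h_x(\tilde z_t)=0$ when $s_t=0$. By~\eqref{eq:rec}, the difference $h_x(z_{t+1})-h_x(z_t)$ has mean
\[ \eta\big[u_t(1-s_t)h_x(c_i)-\tilde z_t+(u_t-x)h_x(\tilde z_t)\big]. \]
Sum over $t$, divide by $\eta T$, and use $0\le h_x\le1$. This gives $|\bar z-x(1-\bar s)h_x(c_i)|\le\eta+2\rho$.
\end{proof}

\begin{lemma}\label{lem:gamma}
$\Av\Gamma_t\ge(\frac{41}{40}-O(\eta))f(O)$. If $f$ is monotone, then $\Av\Gamma_t\ge(\frac54-O(\eta))f(O)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:gamma}, $\Av\Gamma_t$ is a non-negative combination of values of $f$, with total weight $5/2$. The sets that occur are those in~\eqref{eq:gamma} with $Z$ removed. We compute the total weight of the sets containing an element $i$.

Condition as in Lemma~\ref{lem:averages}. If $i\in Z$, the weight is zero. Otherwise it is
\begin{align*}
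K_0&=\bar z+\tfrac14\bar s&&\text{if }i\notin O,\\
K_1&=\bar s+(1-\bar s)c_i+\bar z+\tfrac14(1+\bar s)=\tfrac54+K_0-(1-\bar s)(1-c_i)&&\text{if }i\in O.
\end{align*}
Replace $\bar s$ and $\bar z$ by the values in Lemma~\ref{lem:averages}. By Lemma~\ref{lem:target}, the overall average of $\rho$ is at most $\eta$, so this changes the final weight by $O(\eta)$. Now fix $x=\bx_i$ and average over the draw of $c_i$ and $Z$, setting $K_0=K_1=0$ when $i\in Z$. We claim that $\Ex K_0\le0.225$ and $\Ex K_1\ge5/4$.
\begin{itemize}
\item Suppose $x\le0.9$ and $m(x)\le b(x)$. Then $K_0=b(x)\le0.225$ by Lemma~\ref{lem:scalar}, and $K_1=\frac54+b(x)-m(x)\ge\frac54$.
\item Suppose $x\le0.9$ and $m(x)>b(x)$. The choice of $\pi=\pi(x)$ gives
\[ \Ex K_0=\pi\cdot\tfrac54x+(1-\pi)b(x)=(1-\pi)m(x)\le0.225. \]
Also $\Ex K_1=\frac54+\Ex K_0-(1-\pi)m(x)=\frac54$.
\item Suppose $x>0.9$. Then $\Ex K_0=\frac{0.9}x\cdot\frac x4=0.225$ and $\Ex K_1=\frac{0.9}x\cdot\frac{1+5x}4\ge1.35$.
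\end{itemize}
So each element of $O$ has weight at least $\frac54-O(\eta)$, and every other element has weight at most $\frac9{40}+O(\eta)$. Normalize the total weight to $1$ and apply Claim~\ref{cl:count}.
\end{proof}

\subsection{Combining the bounds}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Lemmas~\ref{lem:lower}, \ref{lem:target} and~\ref{lem:upper} give
\[ (1-\delta)\Av\Gamma_t-2\Av v_t-\tfrac12\Av\hat g(\tilde\bz^{(t)})
\le\Av G_t^*
\le\tfrac12\Av v_t-\tfrac12\Av\hat g(\tilde\bz^{(t)})+\big(\tfrac54n+1\big)\eta. \]
The terms with $\hat g$ cancel, and $(\frac54n+1)\eta\le2\delta^2$. Hence $\Av v_t\ge\frac25(1-\delta)\Av\Gamma_t-\delta$. Recall that $M=1$. The theorem follows from Lemma~\ref{lem:gamma}, since $\frac25\cdot\frac{41}{40}=0.41$ and $\frac25\cdot\frac54=\frac12$.
\end{proof}

\section{Adding knapsack constraints}\label{sec:knapsack}

The target satisfies the knapsack constraints, and each move changes few elements. So if all costs are small, the walk nearly satisfies the constraints too. Let $\kappa=\delta^2/L$.

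\begin{lemma}\label{lem:concentration}
Let $\bw$ be one of the vectors defining $C$, and suppose that $\|\bw\|_\infty\le\kappa$. Then $\Av\max\{0,\bw(S_t)-1\}\le3\delta$.
\end{lemma}
\begin{proof}
Let $Y_t=\bw(S_t)-\langle\bw,\bx\rangle$ and $e_t=\langle\bw,\bu^{(t)}-\bx\rangle$. Then $|Y_t|\le n$ and $|Y_0|\le1$, and Lemma~\ref{lem:target} gives $\Av|e_t|\le\eta$. Given the past, $Y_{t+1}-Y_t$ has mean $\eta(e_t-Y_t)$. Its second moment is at most
\[ \eta\sum_{(A,B)}\lambda^{(t)}_{A,B}\,\bw(A\cup B)^2\le\eta L\kappa\big(\langle\bw,\bu^{(t)}\rangle+\bw(S_t)\big)\le\eta\delta^2(2+e_t+Y_t). \]
Summing the expected changes of $Y_t^2$ and dividing by $\eta T$ gives
\[ -\eta\le\Av\big[2Y_t(e_t-Y_t)+\delta^2(2+e_t+Y_t)\big]. \]
Since $Y_t\le1+Y_t^2$, we obtain $\Av Y_t^2\le(2n+2)\eta+3\delta^2\le6\delta^2$. The lemma follows from $\bw(S_t)-1\le|Y_t|$ and the Cauchy--Schwarz inequality.
\end{proof}

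\begin{proof}[Proof of Theorem~\ref{thm:main} for $d\ge1$]
We first make the costs small by partial enumeration, as in~\cite{KST13}. Let $O^*$ be an optimal solution and $k=\lceil d/(\kappa\delta)\rceil$. We try every feasible set $P$ of size at most $k$, both as a solution and as the start of the procedure below, and we return the best result. We may thus assume that $|O^*|>k$, and that $P$ consists of the first $k$ elements of $O^*$ in greedy order of marginal value. Every $i\in O^*\setminus P$ then satisfies
\begin{equation}\label{eq:small}
f(P\cup\{i\})-f(P)\le f(P)/k,
\end{equation}
and $f(P)\le\OPT$.

Let $V'$ consist of the elements $i\notin P$ that satisfy~\eqref{eq:small}, have $P\cup\{i\}\in\I$, and cost at most $\kappa$ times the remaining budget in every knapsack. Let $O=O^*\cap V'$. At most $d/\kappa$ elements of $O^*\setminus P$ are missing from $V'$, so submodularity gives $f(P\cup O)\ge(1-\delta)\OPT$. On $V'$, define $f'(S)=f(P\cup S)$ and $\I'=\{S:P\cup S\in\I\}$. The family $\I'$ is of the same type as $\I$. Knapsacks with no remaining budget have zero cost on $V'$, and we drop them. We scale the other remaining budgets to $1$, which defines $C$. If $|V'|<2$, we solve this instance directly. Otherwise we run Algorithm~\ref{alg:main} on it; here $M\le\OPT$.

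It remains to repair each recorded set $U$. Let $W=\max\{1,\max_j\bw^j(U)\}$. Order $U$ arbitrarily, and let $a_i$ be the marginal value of $i$ under $f'$ with respect to its predecessors. By submodularity, $a_i\le\OPT/k$ and
\[ f'(U')\ge f'(\emptyset)+\sum_{i\in U'}a_i\qquad\text{for all }U'\subseteq U, \]
with equality for $U'=U$. Maximize $\sum_ia_i\br_i$ over the vectors $\br\in C$ supported on $U$. The vector $\one_U/W$ is feasible, and an optimal vertex has at most $d$ fractional coordinates. Rounding these down gives a set $U'$ such that $P\cup U'$ satisfies all the constraints and
\[ f'(U')\ge f'(U)/W-\delta\,\OPT. \]
Since $f'(U')\le\OPT$, this implies
\[ f'(U)\le f'(U')+\delta\,\OPT+2(W-1)\OPT. \]
Lemma~\ref{lem:concentration} gives $\Av(W-1)\le3d\delta$. So the repair loses at most $(1+6d)\delta\,\OPT$ on average. The theorem now follows from Theorem~\ref{thm:walk}, with $p=O(d/\eps)$.
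\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:exchange}}\label{app:exchange}

Fix $S,O\in\I$. A \emph{ring} is a cyclic sequence of distinct elements $o\in O\setminus S$, each with a set $D(o)\subseteq S\setminus O$ of size at most $2$, such that the following hold.
\begin{itemize}
\item Each element lies in at most two of the sets $D(o)$, and if it lies in two, they are consecutive.
\item For every subset $A$ of the sequence, $(S\setminus D(A))\cup A\in\I$, where $D(A)=\bigcup_{o\in A}D(o)$.
\end{itemize}
We first find weighted rings in which each element of $O\setminus S$ appears with total weight $1$, and each element of $S\setminus O$ with total weight at most $1$. We then cut the rings into moves.

\paragraph{$2$-exchange systems.}
Join each $o\in O\setminus S$ to the elements of the set $D(o)$ from the definition. This graph has maximum degree $2$. Each component that meets $O\setminus S$ is a path or a cycle, and it gives a ring of weight $1$.

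To see that $b$-matchings form a $2$-exchange system, pair up at each vertex as many edges of $O\setminus S$ as possible with edges of $S\setminus O$. Let $D(o)$ be the set of partners of $o$. After any exchange, the degree of a vertex is at most the larger of its degrees in $S$ and in $O$.

\paragraph{Two matroids.}
Contract $S\cap O$ and restrict to the symmetric difference. Add free dummy elements to the smaller of the two sets until their sizes agree, and truncate both matroids to this size. We may thus assume that $S$ and $O$ are disjoint common bases. The dummy elements are deleted from the moves at the end, which preserves feasibility.

For $s\in S$ and $o\in O$, draw an arc $s\to o$ if $S-s+o$ is a base of the first matroid, and an arc $o\to s$ if it is a base of the second. We use two standard facts~\cite[Corollary~39.12a and Theorem~39.13]{Sch03}. First, the arcs of each matroid contain a perfect matching. Second, if the arcs of a matroid contain exactly one perfect matching between $B\subseteq S$ and $A\subseteq O$, then $(S\setminus B)\cup A$ is independent in that matroid.

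By the first fact, there are non-negative weights on the simple directed cycles that cover each vertex with total weight exactly $1$. Choose such weights with maximum sum, and let $K$ be a cycle of positive weight $\mu$. Its arcs form two perfect matchings $E_1,E_2$ of its vertex set, one for each matroid. We claim that both are unique. Suppose, by symmetry, that the first matroid has another one, $E_1'$. Take $E_1$, $E_1'$ and two copies of $E_2$; in this multigraph all in-degrees and out-degrees are $2$. An arc of $E_1'\setminus E_1$ closes a cycle shorter than $K$ with a path of $K$. Remove this cycle and decompose the remaining arcs into simple cycles. Altogether we get at least three cycles, and they cover each vertex of $K$ twice. Replacing $K$ by these cycles, each with weight $\mu/2$, increases the sum of the weights, a contradiction.

For $o\in O$ on $K$, let $D(o)$ be the set of its neighbors on $K$. A subset of a unique perfect matching is the unique perfect matching of its own vertex set. So by the second fact, any set $A$ of such elements can be exchanged for its predecessors in the first matroid, and for its successors in the second. Hence $(S\setminus D(A))\cup A$ is independent in both matroids, and $K$ gives a ring of weight $\mu$.

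\paragraph{Cutting the rings.}
Consider a ring of weight $\mu$. If its length is at most $p$, give weight $\mu$ to the move $(A,D(A))$, where $A$ is the whole sequence. Otherwise, give weight $\mu/p$ to $(A,D(A))$ for every set $A$ of $p$ cyclically consecutive elements. In the latter case, an element of the sequence is added by exactly $p$ of these moves, and an element of $S$ is removed by at most $p+1$ of them. Every move has at most $3p$ elements.

Delete the dummy elements, drop empty moves, and multiply all weights by $p/(p+1)=1-\delta$. In terms of the original sets, each element of $O\setminus S$ is now added with weight $1-\delta$, and each element of $S\setminus O$ is removed with weight at most $1$. No other element is touched. Finally, give weight to single deletions $(\emptyset,\{i\})$ until $\lambda(i)=1$ on $S\setminus O$ and $\lambda(i)=\delta$ on $S\cap O$. The resulting plan has destination $(1-\delta)\one_O$. \qed

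\end{document}
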